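\documentclass[a4paper,11pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\rc}{\rho_{\mathrm c}}
\newcommand{\Nl}{N^{\mathrm{long}}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Feynman Cycles in the Dilute Bose Gas: The Poisson--Dirichlet Law below the Critical Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a three-dimensional Bose gas with a fixed repulsive pair potential in the thermodynamic limit. The density $\rho$ is small and fixed, and the temperature is $\theta$ times the critical temperature of the ideal gas.

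For every $\theta<1$ we prove that the permutation in the path integral for the grand canonical Gibbs state has cycles of length proportional to the volume, and that their relative lengths converge to the Poisson--Dirichlet distribution with parameter one. This law holds exactly at every sufficiently small density. The fraction of particles in these cycles tends to Einstein's condensate fraction $1-\theta^{3/2}$ as $\rho\to0$. For $\theta>1$ there are no such cycles.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and main results}

\subsection{Background and summary}

The partition function of a Bose gas is a sum of positive terms, one for each permutation of the particles. In 1953 Feynman \cite{Feynman} proposed that the phase transition of an interacting Bose fluid is the appearance of very long cycles in this random permutation. For the ideal gas the picture is complete. Below the critical temperature the long cycles contain as many particles as the condensate \cite{Suto93,Suto02}, and their relative lengths follow the Poisson--Dirichlet distribution $\mathrm{PD}(1)$, the law of the cycles of a uniformly random permutation \cite{BU,KVZ}. See \cite{Sun} for other geometries. It is conjectured that a repulsive interaction changes the number of particles in long cycles but leaves the Poisson--Dirichlet law exactly intact \cite{GLU,Ueltschi17}.

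The rigorous evidence comes from related models. It includes Schramm's theorem on random transpositions \cite{Schramm}, infinite cycles in the interchange process in five or more dimensions \cite{ES}, macroscopic loops in reflection positive lattice models \cite{QT}, and Brownian loops interacting through their lengths \cite{DV}. For the gas with a pair potential, K\"onig \cite{Konig} gave a variational description of the free energy in terms of loops and interlacements, and S\"ut\H{o} \cite{Suto17} has put forward an argument for the existence of macroscopic cycles, which we do not use. We are not aware of a result on the law of the cycle lengths.

More is known about Bose--Einstein condensation (BEC) in the sense of the one-particle density matrix. Deuchert, Seiringer and Yngvason \cite{DSY} showed that a dilute trapped gas has, to leading order, the transition temperature and the condensate fraction of the ideal gas, and \cite{DS} treats the homogeneous case. Both papers work in the Gross--Pitaevskii limit, where the scattering length shrinks as the particle number grows. In the thermodynamic limit, the recent preprint \cite{OpenAI} obtains BEC for dilute hard spheres at some positive temperature, far below the transition.

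In this paper we prove Feynman's picture, together with the Poisson--Dirichlet law, for the dilute gas in the thermodynamic limit. The potential, the density and the temperature stay fixed as the volume grows. The result covers every fixed ratio $T/T_{\mathrm c}<1$, as does \cite{DSY}.

\subsection{Notation}

The letters $C,c$ denote positive constants that depend only on the potential and on $\theta$. Further dependence is shown by subscripts. An event holds \emph{with high probability} if its probability tends to one as the side length $L$ of the box tends to infinity. This limit is always taken first. In Sections~\ref{sec:units}, \ref{sec:density}, \ref{sec:network} and the Appendix, $o(1)$ refers to the subsequent dilute limit. Elsewhere it refers to $L\to\infty$, unless stated otherwise.

We write $p_t$ for the kernel of $e^{t\Delta}$ and $W^t_{x,y}$ for the Wiener measure on paths from $x$ to $y$ of duration $t$, with total mass $p_t(x-y)$. Our Gaussian estimates involve only durations that do not grow with $L$. We take $L$ so large that periodic images do not affect them.

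\subsection{The model}

Let $v\geq0$ be a radial, continuous and compactly supported function on $\mathbb R^3$ with $v(0)>0$. On the torus $(\mathbb R/L\mathbb Z)^3$ we consider
\begin{equation}
H_N=-\sum_{i=1}^N\Delta_i+\sum_{1\le i<j\le N}v(x_i-x_j).
\end{equation}
By the Feynman--Kac formula \cite{Ginibre}, the bosonic grand canonical partition function $Z$ at temperature $T=1/\beta$ and chemical potential $\mu$ normalizes the probability measure
\begin{equation}\label{eq:P}
\PP=\frac1Z\sum_{N\ge0}\frac{e^{\beta\mu N}}{N!}\sum_{\sigma\in S_N}e^{-U}\prod_{i=1}^N\dd x_i\,W^\beta_{x_i,x_{\sigma(i)}}(\dd\omega_i),
\qquad U=\sum_{i<j}\int_0^\beta v(\omega_i(t)-\omega_j(t))\,\dd t .
\end{equation}
Given $\rho>0$, we choose $\mu=\mu_L$ such that $\EE N=\rho L^3$. The critical temperature of the ideal gas is $T_{\mathrm c}(\rho)=4\pi(\rho/\zeta(3/2))^{2/3}$.

\subsection{Feynman cycles and the Poisson--Dirichlet distribution}

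Let $\lambda_1\ge\lambda_2\ge\dots$ be the cycle lengths of $\sigma$, followed by zeros. The distribution $\mathrm{PD}(1)$ is the law of the decreasing rearrangement of $u_1,\ (1-u_1)u_2,\ (1-u_1)(1-u_2)u_3,\dots$, where the $u_i$ are independent and uniform on $[0,1]$. These numbers add up to one. Convergence in distribution of sequences refers to the product topology.

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Fix $v$ as above and $\theta>0$ with $\theta\ne1$, and let $T=\theta\,T_{\mathrm c}(\rho)$. There is $\rho_*>0$ such that the following holds for every fixed $\rho\in(0,\rho_*)$.

\emph{(a)} If $\theta<1$, every sequence $L\to\infty$ has a subsequence along which
\begin{equation}\label{eq:main}
\frac1{\rho L^3}(\lambda_1,\lambda_2,\dots)\longrightarrow\nu\,(X_1,X_2,\dots)
\end{equation}
in distribution. Here $(X_i)$ has the law $\mathrm{PD}(1)$, and $\nu$ is independent of $(X_i)$ and bounded below by a positive constant.

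\emph{(b)} If $\theta<1$, then, with the supremum taken over all limits in \eqref{eq:main},
\begin{equation}
\lim_{\rho\to0}\ \sup\ \EE\,\big|\nu-(1-\theta^{3/2})\big|=0 .
\end{equation}

\emph{(c)} If $\theta>1$, then $\lambda_1\le C\ln L$ with high probability.
\end{theorem}

\subsection{Remarks}

\textbf{1.} Part (a) has no error term in $\rho$. Subsequences are needed only for $\nu$. In particular, $(\lambda_i/\lambda_1)_{i\geq1}$ converges to $(X_i/X_1)_{i\geq 1}$ as $L\to\infty$. This limit does not depend on the potential, the density or the temperature.

\textbf{2.} One expects $\nu$ to be a constant at each fixed density. We prove this only in the asymptotic form (b).

\textbf{3.} Part (c) is an immediate consequence of known results. Together with (a) it locates the onset of macroscopic cycles at $T_{\mathrm c}(\rho)$ to leading order.

\textbf{4.} The theorem concerns cycles. We neither assume nor prove BEC for the one-particle density matrix; see \cite{Ueltschi06} for the relation between the two notions. We use the grand canonical ensemble to insert particles, and we use the boundedness of $v$. Hard cores are not covered. No smallness or positive definiteness of $v$ is required.

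\subsection{Supplementary: Units, scattering length and chemical potential}\label{sec:units}

From now on lengths are measured in units of $\sqrt\beta$. Then $\beta=1$, and the density is the fixed number $\bar\rho=\theta^{-3/2}\rc$, where $\rc=\sum_{j\ge1}(4\pi j)^{-3/2}$. The potential becomes $v(x)=a^{-2}v_1(x/a)$, where $v_1$ is fixed and has scattering length one. The dilute limit is $a\to0$. Note that $\int v=Ca$.

Let $R_t$ be Brownian motion with generator $2\Delta$ and $u_t(x)=E_x\exp(-\int_0^tv(R_s)\dd s)$. As $t/a^2\to\infty$, $u_t$ decreases to the solution of $-2\Delta u+vu=0$ that tends to one at infinity, and this solution satisfies $\int vu=8\pi a$. Therefore
\begin{equation}\label{eq:scat}
\int_{\mathbb R^3}(1-u_h)=\int_0^h\!\!\int_{\mathbb R^3}vu_t=8\pi ah\,(1+o(1))\qquad\text{if } h/a^2\to\infty .
\end{equation}

We use the following theorem of Seiringer \cite{Seiringer} and Yin \cite{Yin}. For every fixed $\varrho>0$, the free energy per volume in the thermodynamic limit is
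\begin{equation}\label{eq:free}
f(\varrho)=f_0(\varrho)+4\pi a\big(2\varrho^2-[\varrho-\rc]_+^2\big)+o(a).
\end{equation}
Here $f_0$ belongs to the ideal gas. It is strictly decreasing below $\rc$ and constant above $\rc$. The function $f$ is convex. By the equivalence of ensembles and of boundary conditions \cite{Ruelle,AN}, every limit point $\mu$ of $\mu_L$ is a subgradient of $f$ at $\bar\rho$, and $N/L^3$ concentrates exponentially on the densities at which $\mu$ is a subgradient.

If $\theta>1$, this gives $\mu\le-c$ for small $a$. As $v\ge0$, the expected number of cycles of length $j$ is then at most $CL^3e^{-cj}$, see \eqref{eq:mecke}. This proves Theorem~\ref{thm:main}(c).

In the rest of the paper $\theta<1$. Difference quotients in \eqref{eq:free} give $\mu=8\pi a(\bar\rho+\rc)+o(a)$. Hence there is $\eps_0>0$ such that, for small $a$ and large $L$,
\begin{equation}\label{eq:mu}
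(16\pi\rc+4\eps_0)\,a\le\mu\le Ca,\qquad \EE\,|N/L^3-\bar\rho|=o(1).
\end{equation}

\subsection{Length scales and the proof strategy}

A trajectory collides about once in $n$ periods, and in this time it travels the healing length $\xi$, where
\begin{equation}
n=\lfloor1/a\rfloor,\qquad \xi=\sqrt n .
\end{equation}
A cube of side $\xi$ should contain of order $\xi^3/n=\xi\gg1$ disjoint pieces of long cycles of duration $n$, each of which can be deformed at bounded cost.

Section~\ref{sec:density} proves the two density bounds behind this picture. In Section~\ref{sec:network} we select a sparse random family of pieces that run between neighboring points of a lattice with spacing of order $\xi$. At most lattice points the selected pieces can be reconnected according to an \emph{exactly} uniform permutation. The cycles of $\sigma$ through these points are thus the circuits of a uniformly random matching of incoming to outgoing edges in a directed graph.

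Section~\ref{sec:euler} treats such graphs. We pin a small set of edges and show that the circuits through the pins fill a well connected part of the lattice. The tool is an exact identity for the procedure that deletes the other circuits edge by edge. We also show that the ends of two trajectories can be exchanged, unless their starting points lie in different trees of a random spanning forest. In Section~\ref{sec:final} we deduce that the permutation induced by $\sigma$ on finitely many random particles of the macroscopic cycles is asymptotically uniform. This is the Poisson--Dirichlet law.

Several ingredients are borrowed. The nearest neighbor estimate in Lemma~\ref{lem:upper} follows an idea of Dyson \cite{Dyson}. We use the BEST theorem \cite{BEST} and Wilson's algorithm \cite{Wilson}, which are also combined in \cite{HH}, and the involution in Lemma~\ref{lem:swap} is Fomin's \cite{Fomin}. Binary trees of bad sites are a standard device, see \cite{Rath}. Using an exact identity only where an effective resistance is small is in the spirit of Disertori, Spencer and Zirnbauer \cite{DSZ}.

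\section{Proof of the density bounds}\label{sec:density}

\subsection{Removing loops and strands}

We call the $\omega_i$ in \eqref{eq:P} \emph{unit paths}. For a path $\omega$ of integer duration, $U(\omega)$ is the interaction among its unit paths, and $U(\omega|\eta)$ is its interaction with a collection $\eta$ of unit paths. Concatenating along cycles turns $\PP$ into the Poisson process of loops with intensity $\mathsf M=\sum_j j^{-1}e^{\mu j}\int\dd x\,W^j_{x,x}$, weighted by $e^{-U}$. The Mecke formula gives
\begin{equation}\label{eq:mecke}
\EE\sum_{\text{loops }\omega}g(\omega)=\int\mathsf M(\dd\omega)\,g(\omega)\,\EE\,e^{-U(\omega)-U(\omega|\eta)},
\end{equation}
where $\eta$ has law $\PP$. In the same way the $k$-th factorial moment measure of the loops is at most $\mathsf M^{\otimes k}$. A cycle is \emph{short} if its length is at most $5n$, and \emph{long} otherwise.

If the particles $i,\sigma(i),\dots,\sigma^j(i)$ are distinct, the path of duration $j$ through them is called a \emph{strand}. Strands are disjoint if they have no particle in common. For a function $0\le f\le a$, let $\PP_f$ have density proportional to $\exp\sum_if(x_i)$ with respect to $\PP$, and let $\varrho_k$ be its $k$-particle density.

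\begin{lemma}\label{lem:dom}
Let $1\le j\le5n$. Let $G(\omega^1,\dots,\omega^k;\eta)\ge0$ satisfy, for all $\eta$ and all endpoints,
\[
\int G\,\prod_{r=1}^ke^{-U(\omega^r)-U(\omega^r|\eta)}\,W^j_{x_r,y_r}(\dd\omega^r)\le\prod_{r=1}^k\kappa_r(x_r,y_r).
\]
Let $\sum G$ be the sum over all $k$-tuples of disjoint strands of duration $j$, with $\eta$ the remaining unit paths. With $\bar\kappa_r(x)=\int(\kappa_r(x,y)+\kappa_r(y,x))\dd y$ we have
\begin{equation}\label{eq:dom}
\EE_f\sum G\le C^k\!\int\prod_r\kappa_r(x_r,y_r)\sqrt{\varrho_k(X)\varrho_k(Y)}\,\dd X\dd Y\le C^k\,\EE_f\!\!\sum_{i_1,\dots,i_k\ \mathrm{distinct}}\prod_r\bar\kappa_r(x_{i_r}).
\end{equation}
\end{lemma}

\begin{proof}
Drop the interaction between different strands and integrate over the strands. What remains is a configuration $\eta$ with open paths from $Y$ to $X$, in any order. We assign half of the fugacity factors of $X$ and $Y$ to it, which leaves a factor of at most $e^{(\mu+a)jk}\le C^k$. The total normalized weight of these configurations is the Feynman--Kac formula for the kernel $\gamma_k(Y,X)$ of the $k$-particle density matrix of the state proportional to $e^{\sum f/2}e^{-(H-\mu N)}e^{\sum f/2}$. This kernel is positive semidefinite with diagonal $\varrho_k$. Hence $\gamma_k(Y,X)\le\sqrt{\varrho_k(X)\varrho_k(Y)}\le\frac12(\varrho_k(X)+\varrho_k(Y))$.
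\end{proof}

\subsection{The upper bound on the density}

For a function $g(x,t)$ we write $N(g)=\sum_i\int_0^1g(\omega_i(t),t)\dd t$, and $\int g$ for its integral over space and $t\in[0,1]$. We also put $\psi_x(y)=e^{-|y-x|/\xi}$.

\begin{lemma}\label{lem:upper}
For small $a$ and all $0\le f,g\le a$,
\begin{equation}\label{eq:exp}
\EE\,e^{\sum_if(x_i)}\le e^{C\int f},\qquad \EE\,e^{N(g)}\le e^{C\int g}.
\end{equation}
\end{lemma}

\begin{proof}
We show that $\varrho_1\le C$ under every $\PP_f$. The first bound then follows by differentiating $\ln\EE e^{s\sum f(x_i)}$ in $s$. The second follows from H\"older's inequality in $t$, since the positions have the same law at all times under $\PP$.

Let $0<R<1$ and $a\le cR$. For every finite set $Y$,
\begin{equation}\label{eq:dyson}
-\Delta+\sum_{y\in Y}v(\cdot-y)\ge caR^{-3}\,\one(\operatorname{dist}(\cdot,Y)\le R).
\end{equation}
Indeed, let $B$ be the ball of radius $2R$ about $y$ and $\bar\phi$ the mean of $\phi$ on $B$. We have $\|\phi-\bar\phi\|_{L^6(B)}\le C\|\nabla\phi\|_{L^2(B)}$, and $v\ge ca^{-2}$ on a ball of radius $ca$. H\"older's inequality on the small ball gives $a|\bar\phi|^2\le C\int_B(|\nabla\phi|^2+v(\cdot-y)|\phi|^2)$. By Poincar\'e's inequality the same bound holds for $aR^{-3}\int_B|\phi|^2$. Summing over a maximal $R$-separated subset of $Y$ yields \eqref{eq:dyson}.

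Fix $x_0$ and let $I=\int\psi_{x_0}\varrho_1<\infty$. Cycles of length at most $3n$ contribute at most $C$ to $\varrho_1$, by \eqref{eq:mecke}. Every other particle starts a strand $\omega$ of duration $3n$. A time $t\in[n,2n]$ is \emph{crowded} if a path of the remainder $\eta$ is within distance $R$ of $\omega(t)$ at time $t$ mod $1$. It is \emph{self-crowded} if the same is true for another unit path of $\omega$. We distinguish three kinds of strands.

(i) The diameter exceeds $D\xi$, or the self-crowded times have measure at least $n/4$. By Markov's inequality this has Wiener probability at most $Ce^{-cD^2}+CR^3$.

(ii) The crowded times have measure at least $n/4$. Apply the Feynman--Kac formula on $[n,2n]$ with the potential generated by $\eta$ minus the right side of \eqref{eq:dyson}. The propagator is a contraction on $L^2$. Hence, for every $\eta$,
\[
\int\one_{\mathrm{(ii)}}\,e^{-U(\omega|\eta)}W^{3n}_{x,y}(\dd\omega)\le\|p_n\|_2^2\,e^{-c/R^3}\le Cn^{-3/2}e^{-c/R^3}.
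\]
For (i) and (ii) together we can thus take $\kappa(x,y)=\psi_{x_0}(x)k(x,y)$ in Lemma~\ref{lem:dom}, where $k\le p_{3n}$ and both marginals of $k$ are as small as we wish if $D$ is large and $R$ is small. By Cauchy--Schwarz, $\bar\kappa$ is then a small multiple of $\psi_{x_0}$. We fix $D$ and $R$ so that these strands contribute at most $I/2$.

(iii) Any other strand has no path within distance $R$ during half of $[n,2n]$, and satisfies $\psi_{x_0}(\omega(0))\le e^D\psi_{x_0}(\omega(t))$. At a given $t$, such isolated positions are $R$-separated. Averaging over $t$, these strands contribute at most $Ce^DR^{-3}\xi^3$.

It follows that $I\le C\xi^3$ for all $x_0$. The first inequality in \eqref{eq:dom} now gives, almost everywhere,
$\varrho_1(x)\le C+C\sqrt{\varrho_1(x)}\int p_{3n}(x-y)\sqrt{\varrho_1(y)}\,\dd y\le C+C\sqrt{\varrho_1(x)}$.
\end{proof}

The inequality $y\le se^{y/s}$ and Markov's inequality give the following consequence.

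\begin{corollary}\label{cor:upper}
There is a constant $C_1$ with the following property. Let $(g_x)_{x\in F}$ be nonnegative, with $\int g_x\le s$ and $\sum_xg_x\le as/t$ for some $t\ge1$. Then
\[
\EE\prod_{x\in F}N(g_x)\le(Cs)^{|F|},\qquad\PP\big(N(g_x)>C_1s\ \ \forall x\in F\big)\le e^{-t|F|}.
\]
The same holds with $\sum_ig_x(x_i)$ in place of $N(g_x)$.
\end{corollary}

\subsection{The lower bound on the density of long cycles}

Let $\Nl(g)$ be the part of $N(g)$ that comes from long cycles. The next lemma is where we use $\theta<1$. In a region without long cycles, a new long loop pays $8\pi a\rc$ per period for avoiding the short loops and the same for avoiding itself. By \eqref{eq:mu} it gains more than that from the chemical potential.

\begin{lemma}\label{lem:lower}
There is $c_0>0$ such that, for small $a$ and every $\xi$-separated set $F$,
\[
\PP\big(\Nl(\psi_x)\le c_0\xi^3\ \ \forall x\in F\big)\le e^{-c\xi|F|}.
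\]
\end{lemma}

\begin{proof}
Let $\PP^s$ have density proportional to $\exp(-s\sum_{x\in F}\Nl(\psi_x))$. Choose $s_0=ca$ with $s_0\sum_x\psi_x\le\eps_0a$. It suffices to prove
\begin{equation}\label{eq:firstmoment}
\EE^s\Nl(\psi_x)\ge2c_0\xi^3\qquad(x\in F,\ 0\le s\le s_0),
\end{equation}
because integration in $s$ and Markov's inequality then give the bound $\exp(-s_0c_0\xi^3|F|)$. Suppose that \eqref{eq:firstmoment} fails for some $x$ and $s$.

\emph{The trial loop.} Let $D$ be a large integer and $\delta>0$ small. Put $n_1=Dn$, $J=\lfloor\delta\sqrt{n_1}\rfloor$ and $n_2=Jn_1$. Take $J$ independent points with density $p_{n_1/2}(\cdot-x)$ and join them cyclically by Brownian bridges of duration $n_1$, called blocks. Let $\mathbf P_0$ be the joint law of this loop $\omega$ and of an independent $\eta$ with law $\PP^s$. A Gaussian computation shows:
\begin{itemize}
\item Inside a block the increments are exactly Brownian.
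\item Every position has density $p_{n_1/2}(\cdot-x)\le C_D\xi^{-3}\psi_x$.
\item Two positions at cyclic time distance $j$ differ by a Gaussian vector of variance at least $c\min(j,n_1)$.
\item The logarithm of the density of $\int\dd y\,W^{n_2}_{y,y}$ with respect to the law of $\omega$ has mean at least $-CJ$.
\end{itemize}
Apply \eqref{eq:mecke} for $\PP^s$ with $g(\omega)=\int_0^{n_2}\psi_x(\omega(t))\dd t$ on loops of length $n_2$. For any law $\mathbf P_1$ under which $\eta$ and the positions of $\omega$ at integer times are distributed as under $\mathbf P_0$, Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\ln\EE^s\Nl(\psi_x)\ge(\mu-\eps_0a)n_2-CJ+\mathbf E_1\ln(g/n_2)-\mathcal C .
\end{equation}
The cost $\mathcal C$ is $\mathbf E_1[U(\omega)+U(\omega|\eta)]$ plus the relative entropy of $\mathbf P_1$ with respect to $\mathbf P_0$.

\emph{The choice of $\mathbf P_1$.} Given $\eta$ and the positions at integer times, we sample the unit paths $\omega_1,\dots,\omega_{n_2}$ of $\omega$ in turn. Let $V(\cdot,\cdot)$ be the interaction of two unit paths. Let $V_i$ be the interaction of $\omega_i$ with $\eta$ and $\omega_1,\dots,\omega_{i-1}$, and let $Y_i=E_iV_i$, where $E_i$ averages $\omega_i$ over the free bridge. If $Y_i\le\delta$, we sample $\omega_i$ with density $e^{-V_i}/E_ie^{-V_i}\le e^\delta$. Otherwise we sample it freely. The cost of the step is $-\ln E_ie^{-V_i}\le e^\delta E_i(1-e^{-V_i})$ in the first case and $Y_i$ in the second. Each unit path has conditional density at most $e^\delta$. Thus $\mathbf E_1\ln(g/n_2)\ge-C_D$ and
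\begin{equation}\label{eq:cost}
\mathcal C\le e^{2\delta}\,\mathbf E_0\sum_{\text{pairs}}(1-e^{-V})+\sum_i\mathbf E_1\big[Y_i\one(Y_i>\delta)\big],
\end{equation}
where at least one member of each pair belongs to $\omega$.

\emph{The first term.} Divide $[0,1]$ into intervals of length $h=1/n$ and use subadditivity of $1-e^{-V}$. On one interval, the unit paths of the short loops have intensity at most $\sum_{j\le5n}e^{\mu j}p_{j-h}(0)=\rc+o(1)$ times Wiener measure started from Lebesgue measure. By \eqref{eq:scat} they contribute at most $8\pi a(\rc+o(1))n_2$.

For two unit paths at lag $j$ in one block, consider $\omega(t'+j)-\omega(t')$ for $t'\in[t,t+h]$. It has the increments of $R$, and it contains the independent summand $\omega(t+j)-\omega(t+h)$, whose density is at most $p_{j-h}(0)$. These pairs therefore contribute at most $8\pi a(\rc+o(1))n_2$ as well.

For all other pairs we use $1-e^{-V}\le V$. Those in different blocks contribute at most $Ca(J\sqrt{n_1}+n_2^2n_1^{-3/2})\le Ca(\delta+o(1))n_2$. Since \eqref{eq:firstmoment} fails, those involving a long loop of $\eta$ contribute at most $C_Dc_0an_2$.

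\emph{The second term.} Write $Y_i=Y_i'+Y_i''$. Here $Y_i'$ collects the interactions at times in $[\delta,1-\delta]$ with short loops and with the $\omega_j$ within cyclic distance $1/\delta$ of $i$. The first moment bounds just used give $\mathbf E_1Y_i''\le(C\sqrt\delta+C_Dc_0)a$. At times in $[\delta,1-\delta]$ the free bridge has density at most $C_\delta$. Moreover, at a fixed time, the one- and two-particle densities of the short loops are bounded, because $\sum_jp_j(0)\le C$ for the sum over $j\le 5n$. Hence $\mathbf E_1(Y_i')^2\le C_\delta a^2$. Finally, $Y_i\one(Y_i>\delta)\le2Y_i''+4(Y_i')^2/\delta$.

Altogether $\mathcal C\le(16\pi\rc+C\sqrt\delta+C_Dc_0+o(1))an_2$. Choose $D$ such that $CJ\le\eps_0an_2$, and then $\delta$ and $c_0$ such that $\mathcal C\le(16\pi\rc+\eps_0)an_2$. By \eqref{eq:mu} and \eqref{eq:jensen}, $\ln(2c_0\xi^3)\ge\eps_0an_2-C_D$. This is false for small $a$, since $an_2$ is of order $\xi$.
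\end{proof}

\section{Construction of the exchange network}\label{sec:network}

\subsection{Links and open sites}

Let $b$ be a large even integer, an absolute constant fixed in Lemma~\ref{lem:carpet}. Given a large $K$, write $L=b^{k_1}\ell$ with $k_1\in\mathbb N$ and $K\xi\le\ell<bK\xi$. Let $\Lambda$ be the cubic lattice of spacing $\ell$ on the torus. Distances between sites are measured in the maximum norm and in units of $\ell$. Let $Q_x(s)$ be the cube of side $2s\ell$ centered at $x$. The \emph{cell} of $x$ is $Q_x(1/2)$. A \emph{bond} $e=(x,y)$ is a pair of nearest neighbors with $x$ even and $y$ odd.

The construction has three more parameters: a large number $\bar q$, an integer $\tau\ll n$ and a radius $r\ll\sqrt\tau$. The numbers $\bar q$, $\tau/n$ and $r^2/\tau$ stay bounded away from zero and infinity as $a\to0$. Let $B_x$ be the ball of radius $r$ about $x$.

Mark each particle independently with probability $q=\bar q/\xi^3$. A \emph{piece} is a strand of duration $5n$ whose first particle is marked and whose other $5n$ particles are not. Different pieces are disjoint. A piece $\omega$ is a \emph{link} on the bond $(x,y)$ if
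\begin{equation}\label{eq:link}
\begin{aligned}
&\omega([0,3n])\subset Q_x(3),&&\omega([2n-\tau,2n])\subset Q_x(\tfrac14),&&\omega(2n-\tau),\,\omega(2n)\in B_x,\\
&\omega([2n,5n])\subset Q_y(3),&&\omega([3n,3n+\tau])\subset Q_y(\tfrac14),&&\omega(3n),\,\omega(3n+\tau)\in B_y.
\end{aligned}
\end{equation}
The two parts of duration $\tau$ are its \emph{windows} at $x$ and at $y$. Let $d_x$ be the number of windows at $x$, the $i$-th of which runs from $u_i$ to $w_i$. For a permutation $\varsigma$ of them put
\[
Z_x(\varsigma)=\int e^{-U_x}\prod_{i=1}^{d_x}\one\big(\omega^i\subset Q_x(\tfrac14)\big)\,W^\tau_{u_i,w_{\varsigma(i)}}(\dd\omega^i).
\]
Here $U_x$ consists of all interactions that involve the $\omega^i$ when they replace the windows at $x$. Let $O_x=N(\one_{Q_x(9/2)})$. Given the marked configuration, we declare the sites \emph{open} independently, with probabilities
\begin{equation}\label{eq:open}
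o_x=\one(\text{each bond at $x$ has at least $m$ links})\ e^{-[O_x-C_1(9\ell)^3]_+^3}\ \frac{\min_\varsigma Z_x(\varsigma)}{Z_x(\mathrm{id})},
\end{equation}
where $m$ is a large integer. The other sites are \emph{closed}. The exponential factor is needed only in Lemma~\ref{lem:visit}.

Cut the cycles at the ends of all windows at open sites. The resulting stretches are the edges of a directed multigraph on the open sites, the \emph{exchange network}. A site $x$ has $d_x$ incoming and $d_x$ outgoing edges, and $\sigma$ matches the former to the latter. A link between open sites $x,y$ gives an edge from $x$ to $y$, which we also call a link. Let $\mathcal F$ be generated by the set of open sites and the marked configuration with the interiors of the windows at open sites erased. It determines the network and the number of particles on each edge.

\begin{lemma}\label{lem:uniform}
Given $\mathcal F$, the matchings at the open sites are independent and uniform.
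\end{lemma}

\begin{proof}
First erase the windows at all sites. Even sites carry only first windows and odd sites only second windows. Hence refilling the windows at each $x$ by unmarked paths in $Q_x(1/4)$, with any matching, again produces pieces that satisfy \eqref{eq:link}. No other piece is changed or created, because a link can be entered only through its marked first particle. The number of links on each bond and the $O_x$ are the same for all fillings. Windows at different sites do not interact. By \eqref{eq:P}, the fillings at different sites are therefore conditionally independent, and the matching $\varsigma$ at $x$ has weight $Z_x(\varsigma)$. The probability $o_x$ depends on the fillings only through the factor $1/Z_x(\varsigma)$, which cancels this weight.
\end{proof}

\subsection{Closed sites are rare}

A family of events $(A_x)_{x\in\Lambda}$ is \emph{$\eps$-rare} if $\PP(\bigcap_{x\in F}A_x)\le\eps^{|F|}$ for all $F\subset\Lambda$.

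\begin{proposition}\label{prop:rare}
Let $K$ be sufficiently large. For all $m$ and $\eps>0$ one can choose $\bar q,\tau,r$ such that, for small $a$, the events $\{x\text{ is closed}\}$ are $\eps$-rare.
\end{proposition}

\begin{proof}
Call $F$ separated if its sites have mutual distance at least $20$. A bound $\eps^{|F|}$ for separated sets implies $\eps^c$-rarity. A union of $j$ families that are $\eps$-rare is $j\eps^{1/j}$-rare. It thus suffices to cover the events $\{x\text{ is closed}\}$ by a fixed number of \emph{negligible} families, by which we mean families that obey the bound on separated sets with a parameter as small as we wish. Below, $F$ is separated.

For a bond $e$, let $\Theta_e$ be the measure $n^{-3/2}\int\dd z\,\dd z'\,W^{3n}_{z,z'}$ on paths indexed by $[n,4n]$, restricted to those that satisfy \eqref{eq:link} on this interval. Let $\vartheta$ be its mass and $I=\int_{B_x}\int_{B_x}p_\tau$. Decomposing at the ends of the windows shows that $\vartheta$ is comparable to $n^{-3}I^2$, and that for $x\in e$
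\begin{equation}\label{eq:theta}
W^{3n}_{z,z'}(\text{\eqref{eq:link} holds on }[n,4n])\ge c_K\vartheta n^{-3/2}\quad(z,z'\in Q_x(1)),\qquad W^{5n}_{u,w}(\text{link on }e)\le C\vartheta n^{-3/2}.
\end{equation}
These constants do not depend on $\tau$ and $r$. We put $\bar q=\bar m/\vartheta$, and we may assume $\vartheta\le1$. The parameters will be chosen in the order $\delta,\bar m,d_0,\delta',\tau/n,r^2/\tau,a$.

\emph{Step 1: there are many pieces in $Q_x(1)$.} Let $\varphi_x(i)$ be the time that $\omega_i$ spends in the cell of $x$. The integral of $\psi_x$ outside this cell is at most $Ce^{-K/4}\xi^3$. For large $K$, Lemma~\ref{lem:lower} and Corollary~\ref{cor:upper} show that $\sum_{i\text{ long}}\varphi_x(i)\ge c_0\xi^3/2$ outside negligible families.

Fix paths for which this holds on $F$. For a piece, $\varphi_x$ refers to its first particle. Put $\varphi=\sum_{x\in F}\varphi_x\le1$. Divide the long cycles into arcs of $5n+1$ to $10n+1$ particles, and color them with three colors so that neighboring arcs differ. At most two pieces start in an arc, and the pieces starting in different arcs of one color are independent. H\"older's inequality gives, for the expectation over the marks,
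\[
E\exp\Big(-t\sum_{\text{pieces}}\varphi\Big)\le\exp\Big(-t(1-3t)\,q(1-q)^{5n}\sum_{i\text{ long}}\varphi(i)\Big).
\]
With $t=1/12$ we get $\sum_{\text{pieces}}\varphi_x\ge c_0\bar q/4$, outside a family with parameter $e^{-c\bar q}$.

A piece with $\varphi_x>0$ that leaves $Q_x(1)$ has diameter at least $K\xi/2$. Call such a piece \emph{wide}. Expand $\prod_{\text{wide}}(1+2\varphi)$, apply Lemma~\ref{lem:dom} to each order, resum, and use \eqref{eq:exp}. This gives
\begin{equation}\label{eq:wide}
\EE\exp\sum_{\text{wide pieces}}\varphi\le\exp\big(C\bar qK^3e^{-cK^2}|F|\big).
\end{equation}
So for large $K$ and $\bar m$, at least $c_0\bar q/8$ pieces lie in $Q_x(1)$, outside negligible families.

\emph{Step 2: few of them are trapped.} A piece in $Q_x(1)$ with endpoints $u,w$ and remainder $\eta$ is \emph{trapped} if
\[
\int\one(\omega\subset Q_x(1))\,e^{-U(\omega)-U(\omega|\eta)}W^{5n}_{u,w}(\dd\omega)\le\delta n^{-3/2}.
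\]
This does not depend on pieces near the other sites of $F$. Lemma~\ref{lem:dom} with $\kappa_x=\delta n^{-3/2}\one_{Q_x(1)\times Q_x(1)}$ and Corollary~\ref{cor:upper} give
\begin{equation}\label{eq:trapped}
\EE\prod_{x\in F}\#\{\text{trapped pieces in }Q_x(1)\}\le(C_K\delta\bar q)^{|F|}.
\end{equation}
For small $\delta$ we may thus assume that $Q_x(1)$ contains at least $c_0\bar q/16$ untrapped pieces.

\emph{Step 3: there are at least $m$ links.} The mean of $U(\omega|\eta)$ under $\Theta_e/\vartheta$ is $N(g_e)$, evaluated on $\eta$, for a deterministic function $g_e$ supported near $e$. It satisfies $\int g_e\le Can\le C$. Since the one-time marginals of $\Theta_e$ have density at most $n^{-3/2}$, also $g_e\le C\vartheta^{-1}n^{-3/2}=o(a)$. Call $e$ \emph{regular} if $N(g_e)\le C$. By Corollary~\ref{cor:upper}, irregularity is negligible, with parameter $o(1)$.

Let $x\in e$, let $e$ be regular for $\eta$, and let $u,w\in Q_x(1)$ be untrapped. We claim that
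\begin{equation}\label{eq:resample}
\int\one(\text{link on }e)\,e^{-U(\omega)-U(\omega|\eta)}W^{5n}_{u,w}(\dd\omega)\ge c_{K,\delta}\,\vartheta n^{-3/2}.
\end{equation}
Restrict $W^{5n}_{u,w}$ to links whose outer parts, on $[0,n]$ and $[4n,5n]$, lie in $Q_x(1)$. Weight it by those interactions that do not involve the inner part. By \eqref{eq:theta} and the absence of a trap, this measure has mass at least $c_K\delta\vartheta n^{-3/2}$. Its marginal on the inner part is at most $Cn^{-3/2}\Theta_e$, so the interaction of the inner part with $\eta$ has integral at most $C\vartheta n^{-3/2}$. To bound the integral of $U(\omega)$, drop the confinement and condition on the four ends of the windows. Lemma~\ref{lem:bridge} gives the bound $Cn^{-9/2}I^2\le C_K\vartheta n^{-3/2}$. Jensen's inequality proves \eqref{eq:resample}.

Without the indicator, the integral in \eqref{eq:resample} is at most $Cn^{-3/2}$. Given the marks and everything outside such a piece, it is therefore a link on $e$ with probability at least $c_{K,\delta}\vartheta$. For one piece at each site of $F$ these bounds multiply, because the links do not interact with each other.

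Fix a bond $e_x$ at each $x\in F$. Let $A$ be the event that for all $x\in F$ there are $c_0\bar q/16$ or more untrapped pieces in $Q_x(1)$, while $e_x$ is regular and has fewer than $m$ links. Call a tuple of distinct pieces indexed by $F$ suitable if, once they are all removed, their endpoints lie in the respective $Q_x(1)$ and are untrapped, and each $e_x$ is regular and has fewer than $m$ other links. This property does not involve the paths of the chosen pieces. On $A$ there are at least $(c_0\bar q/16)^{|F|}$ suitable tuples. In any configuration, at most $m^{|F|}$ suitable tuples consist of links on the $e_x$. Hence
\[
\PP(A)\,(c_0\bar q/16)^{|F|}(c_{K,\delta}\vartheta)^{|F|}\le m^{|F|},
\]
and these events are negligible if $\bar m=\bar q\vartheta$ is large.

\emph{Step 4: there are not too many links.} The second bound in \eqref{eq:theta} and Lemmas~\ref{lem:dom} and~\ref{lem:upper} give
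\begin{equation}\label{eq:degree}
\EE\prod_{x\in F}d_x\le(C_K\bar m)^{|F|},\qquad\EE\,d_x^2\le C_K\bar m^2 .
\end{equation}
Thus $\{d_x>d_0\}$ is negligible for some $d_0$ that does not depend on $\tau$ and $r$.

\emph{Step 5: the weights $Z_x(\varsigma)$ are nearly equal.} For a window at $x$ from $u$ to $w$, let $V(z,t)$ be the potential generated by all other unit paths, extended periodically in $t$, and let
\[
\Phi=\int_0^\tau\!\!\int_{Q_x(1/2)}\big(p_t(z-u)+p_{\tau-t}(z-w)\big)V(z,t)\,\dd z\,\dd t .
\]
The window is \emph{poor} if $\Phi>\delta'$, or if another particle lies within distance $\sqrt a$ of $u$ or of $w$.

Suppose that $d_x\le d_0$ and that no window at $x$ is poor. The bridge from $u_i$ to $w_j$ has density at most $C(p_t(z-u_i)+p_{\tau-t}(z-w_j))$, and it leaves $Q_x(1/4)$ with probability at most $C\tau/n$. From $e^{-U_x}\ge1-U_x$ and Lemma~\ref{lem:bridge} we get, for every $\varsigma$,
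\[
1\ge\frac{Z_x(\varsigma)}{p_\tau(0)^{d_x}}\ge e^{-d_0r^2/\tau}\big(1-Cd_0(\delta'+\tau/n)-o(1)\big).
\]
This is as close to one as we wish if $\delta'$, $\tau/n$ and $r^2/\tau$ are small.

It remains to exclude poor windows. Consider a link on $e$ with remainder $\eta$. The mean under $\Theta_e/\vartheta$ of the contribution of $\eta$ to $\Phi$ is $N(g_e')$, with $\int g_e'\le C\tau/n$ and $g_e'=o(a)$. By Corollary~\ref{cor:upper} we may assume that $N(g_e')\le C\tau/n$ and that the cell of $x$ contains at most $C_1\ell^3$ particles. The paths with a window end within $\sqrt a$ of a particle of $\eta$ then have $\Theta_e$-measure $o(1)$.

The contribution of the link itself can be estimated under the unrestricted bridge. A position at time distance $s$ from the start of the window contributes at most $Ca(t+s)^{-3/2}$ on average to the first term of $\Phi$ at time $t$, and similarly for the second term. The total is at most $Ca\sqrt\tau=o(1)$. Another particle of the link is within $\sqrt a$ of a window end with probability at most $Ca^{3/2}$. Lemma~\ref{lem:dom} and Corollary~\ref{cor:upper} now bound the probability that these assumptions hold and every site of $F$ has a poor window by $(C_K\bar m\,\tau/(n\delta')+o(1))^{|F|}$. This is negligible for small $\tau/n$.

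Finally, $\{O_x>C_1(9\ell)^3\}$ is negligible by Corollary~\ref{cor:upper}. Outside all these families, $o_x$ is as close to one as we wish, and the sites are opened independently.
\end{proof}

\section{Random matchings on Eulerian networks}\label{sec:euler}

\subsection{Preparatory lemmas}

A \emph{network} is a finite directed multigraph in which each vertex $x$ has the same number $d_x\ge1$ of incoming and outgoing edges. An edge $e$ runs from $e^-$ to $e^+$. A \emph{matching} is a bijection from the incoming to the outgoing edges at each vertex. It divides the edges into circuits. Given a set $\cP$ of \emph{pinned} edges, a circuit and its edges are \emph{live} if the circuit meets $\cP$, and \emph{dead} otherwise. Put
\[
\cL=\operatorname{diag}(d_x)-\sum_{e\notin\cP}|e^-\rangle\langle e^+| .
\]
Since in- and out-degrees agree, real functions $\phi$ satisfy
\begin{equation}\label{eq:form}
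\langle\phi,\cL\phi\rangle=\frac12\sum_{e\notin\cP}\big(\phi(e^+)-\phi(e^-)\big)^2+\frac12\sum_{e\in\cP}\big(\phi(e^+)^2+\phi(e^-)^2\big).
\end{equation}
A \emph{forest} is a choice of one outgoing edge at each vertex such that, from every vertex, the chosen edges lead to a pinned edge. We write $x\sim y$ if $x$ and $y$ lead to the same first pinned edge. By the matrix-tree theorem there are $\det\cL$ forests, and by the BEST theorem \cite{BEST}
\begin{equation}\label{eq:best}
\#\{\text{matchings without dead circuits}\}=\det\cL\ \prod_x(d_x-1)!\,.
\end{equation}
To reduce this to the usual count of Eulerian circuits, route all pinned edges through one new vertex.

Next we describe the subsets of $\Lambda$ on which we work. For $0\le k\le k_1$ divide $\Lambda$ into nested cubes of $b^{3k}$ sites, called \emph{$k$-blocks}. The $(k-1)$-blocks in a $k$-block are its children. Let $k_0$ be the least integer with $2^{k_0}\ge\ln^2L$, so that $b^{k_0}$ is at most a power of $\ln L$. Fix a $k_0$-block $Q_*$.

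A \emph{carpet} is obtained by retaining all blocks of level $k_0$ or higher and then, in each retained $k$-block with $1\le k\le k_0$, all children with at most one exception. We identify it with the set $\Omega$ of retained sites. A site is \emph{deep} if all sites within distance $10$ belong to $\Omega$. A set $F$ is \emph{thin} if $|F|\le2^{k_0}$ and every $k$-block contains at most $2^k$ of its sites, for all $k$. Let $\cE(\phi)$ be the sum of $(\phi(x)-\phi(y))^2$ over the bonds in $\Omega$.

\begin{lemma}\label{lem:carpet}
For sufficiently large $b$, and $\gamma$ defined by $b^{3\gamma}=2$, every carpet $\Omega$ has the following properties.
\begin{enumerate}
\item[(a)] If $F\subset\Omega$ is thin, then $\sum_F\phi^2\le C\,\cE(\phi)+C\sum_{\Omega\cap Q_*}\phi^2$.
\item[(b)] If $\phi$ vanishes on a nonempty set $S\subset\Omega$, then $|\Omega|^{-1}\sum_\Omega\phi^2\le C|S|^{-\gamma}\cE(\phi)$.
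\item[(c)] Every continuous path of diameter at least $b^{k_0}\ell$ in the maximum norm meets the cell of a deep site.
\end{enumerate}
\end{lemma}

\begin{proof}
For a retained block $Q$ define $\phi_Q$ recursively as the mean over its retained children, and let $\bar\phi=\phi_\Lambda$. Let $\cE_k$ be the sum of $(\phi_Q-\phi_{Q'})^2$ over adjacent retained $k$-blocks. The retained children of one block, or of two adjacent blocks, form a box with sides $b$ or $2b$ from which at most two points are missing. This graph satisfies a Poincar\'e inequality with constant $Cb^2$, where $C$ is independent of $b$, because the missing points can be bypassed by detours of bounded length. Hence $\cE_k\le(C/b)\cE_{k-1}\le\cE_{k-1}/4$ for large $b$.

Let $\phi_k(x)$ be the value on the $k$-block of $x$. If $S\subset\Omega$ has at most $s_k$ sites in each $k$-block, the Poincar\'e inequality gives, with constants now depending on $b$,
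\begin{equation}\label{eq:telescope}
\sum_S(\phi_k-\phi_{k+1})^2\le Cs_k4^{-k}\cE(\phi).
\end{equation}
For a thin set take $s_k=2^k$. The triangle inequality gives $\sum_F(\phi-\bar\phi)^2\le C\cE(\phi)$. Moreover, $(\bar\phi-\phi_{Q_*})^2\le C4^{-k_0}\cE(\phi)$ and $\phi_{Q_*}^2\le(b^3-1)^{-k_0}\sum_{\Omega\cap Q_*}\phi^2$. As $|F|\le2^{k_0}$, (a) follows.

For general $S$ take $s_k=\min(b^{3k},|S|)\le2^k|S|^{1-\gamma}$. Then $|S|^{-1}\sum_S(\phi-\bar\phi)^2\le C|S|^{-\gamma}\cE(\phi)$. Applying this to $S$ and to $\Omega$ proves (b).

For (c) we show by downward induction that there is a subpath of diameter at least $b^k\ell$ such that all $k$-blocks within ten blocks of it are retained. This is clear for $k=k_0$. Given such a subpath, shorten it to diameter $b^k\ell$ and choose a coordinate in which it has this extent. The $k$-blocks within one block of it have at most $125$ discarded children. Enlarge each of these by $11b^{k-1}\ell$ in all directions. For large $b$, their projections leave a free interval of length $b^{k-1}\ell$ in the range of the chosen coordinate. A subpath crossing this interval has the required property at level $k-1$.
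\end{proof}

\subsection{The live edges contain a carpet}

Consider the exchange network together with a set $\cP$ of pinned edges that contains all its links on bonds inside $Q_*$. We assume that the matching is uniform given $\mathcal F$ and $\cP$, and that closed sites are $\eps$-rare. A carpet is \emph{good} if it contains at least half of $\Lambda$, its sites are open, and each of its bonds carries a live link.

\begin{proposition}\label{prop:live}
If $\eps'=\eps+1/m$ is below an absolute constant, there is a random set $\Omega_*\subset\Lambda$ with the following properties.
\begin{enumerate}
\item[(a)] With high probability $\Omega_*$ is a good carpet.
\item[(b)] $\PP(x\notin\Omega_*)\le C\eps'+o(1)$, uniformly in $x$.
\item[(c)] Given $\mathcal F$ and $\cP$, each link has probability at most $C/m$ of being dead with both ends in $\Omega_*$.
\end{enumerate}
\end{proposition}

\begin{proof}
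In Steps 1--3 the network and $\cP$ are fixed.

\emph{Step 1: listing the dead edges.} Enumerate the unpinned edges as $e_1,e_2,\dots$ and let $\cP_i=\cP\cup\{e_j:j>i\}$. In stage $i$ we ask whether the circuit through $e_i$ avoids $\cP_i$. If it does, we list its edges one at a time, beginning with $e_i$. In either case we then announce the end of the stage. In this way exactly the dead edges are listed. A \emph{history} $h$ is the record of this procedure up to some moment.

Suppose that $h$ ends with the announcement for stage $i$. The matchings compatible with $h$ are the matchings of the unlisted edges in which every circuit meets $\cP_i$. By \eqref{eq:best}, $h$ has probability $c_h\det\cL_h$. Here $\cL_h$ belongs to the network of unlisted edges with pins $\cP_i$, and $c_h>0$ depends only on degrees. Vertices without edges are omitted.

Suppose instead that $h$ ends within stage $i$, after a trail from $x$ to $y$ has been listed. Replace this trail by one edge $e_*$ from $x$ to $y$, and let $\cL_h$ belong to the unlisted edges together with $e_*$, with pins $\cP_i\cup\{e_*\}$. A matching is compatible with $h$ if it has no dead circuit when $e_*$ is pinned, but has one when $e_*$ is not. So $h$ has probability
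\[
c_h\big(\det\cL_h-\det(\cL_h-|x\rangle\langle y|)\big)=c_h\,(\operatorname{adj}\cL_h)_{yx}.
\]
In both cases we write the probability as $c_h\mathsf D_h(\cL_h)$.

\emph{Step 2: an identity.} Fix a set $A$ of edges and $w\ge1$. For $S\subset A$, let $P_S(h)$ be the probability of $h$ when the procedure is run with $\cP_i\cup S$ in place of $\cP_i$. It vanishes if $h$ lists an edge of $S$. Otherwise it is given by the formulas of Step~1, with the terms $|e^-\rangle\langle e^+|$, $e\in S$, deleted from $\cL_h$. Now $\mathsf D_h$ is affine in the coefficient of each such rank one term. Therefore
\begin{equation}\label{eq:W}
\mathsf W(h):=\sum_{S\subset A}w^{|A\setminus S|}(1-w)^{|S|}P_S(h)=w^{\#\{\text{listed edges of }A\}}\,c_h\mathsf D_h(\cL_h^w),
\end{equation}
where $\cL_h^w=\cL_h-(w-1)\sum|e^-\rangle\langle e^+|$, the sum running over the unlisted edges of $A\setminus\cP_i$. Each $P_S$ is a probability law. Hence for any stopping rule the stopped histories satisfy
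\begin{equation}\label{eq:sumone}
\sum_h\mathsf W(h)=1 .
\end{equation}
If $h$ lists all of $A$, then $\mathsf W(h)=w^{|A|}P_\emptyset(h)$. Moreover,
\begin{equation}\label{eq:positive}
\mathsf W(h)\ge0\qquad\text{if }\langle\phi,\cL_h^w\phi\rangle\ge0\text{ for all real }\phi .
\end{equation}
Indeed, for $t>0$ the matrix $\cL_h^w+t$ then has nonpositive off-diagonal entries and spectrum in the open right half plane. Its determinant is positive, and its inverse $\int_0^\infty e^{-s(\cL_h^w+t)}\dd s$ has nonnegative entries. Let $t\to0$.

\emph{Step 3: the shrinking carpet.} Along the procedure we define an increasing set of bad sites. Initially these are the closed sites. For $1\le k\le k_0$, a $k$-block is bad if it has at least two bad children. If no $k_0$-block is bad, let $\Omega$ be the set of sites that lie in no bad block of any level. This is a carpet. Otherwise let $\Omega=\emptyset$. Whenever the listing of an edge leaves a bond of $\Omega$ with fewer than $m/2$ unlisted links, its even site becomes bad and is called a \emph{seed}. Thus $\Omega$ decreases, and after each update all its bonds have at least $m/2$ unlisted links. Let $\Omega_*$ be its final value.

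A link is \emph{lost} if it is listed at a moment when both its ends are in $\Omega$. Let $A$ be a set of links whose even ends are distinct and form a thin set. We claim that
\begin{equation}\label{eq:lost}
P_\emptyset(\text{all links of $A$ are lost})\le(C/m)^{|A|}.
\end{equation}
We may assume that initially all their ends lie in $\Omega$. Stop when all of $A$ is listed, when an unlisted link of $A$ has an end outside $\Omega$, or when the procedure ends. Let $h$ be a stopped history and $\Omega'$ the carpet just before its last step. Then $\Omega'$ contains the ends of the unlisted links of $A$, and each of its bonds has at least $m/2-1$ links not listed in $h$. Every site of $\Omega'\cap Q_*$ is incident to at least $m$ pinned links. By \eqref{eq:form} and Lemma~\ref{lem:carpet}(a), applied to $\Omega'$,
\[
\langle\phi,\cL_h\phi\rangle\ge cm\Big(\cE(\phi)+\sum_{\Omega'\cap Q_*}\phi^2\Big)\ge c'm\sum_{e\in A\text{ unlisted}}|\phi(e^-)\phi(e^+)| .
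\]
With $w=1+c'm$, every term in \eqref{eq:sumone} is therefore nonnegative by \eqref{eq:positive}. If all links of $A$ are lost, the stopped history lists all of $A$. This proves \eqref{eq:lost}. The case $|A|=1$ gives (c).

\emph{Step 4: counting bad blocks.} A seed is the even end of a bond on which at least half of the links are lost. For a thin set $F$, choose one of the six bonds at each site and a uniformly random link on it. Then \eqref{eq:lost} shows that $F$ consists of seeds with conditional probability at most $(C/m)^{|F|}$. Since the closed sites are $\mathcal F$-measurable and $\eps$-rare, all sites of $F$ are eventually bad with probability at most $(C\eps')^{|F|}$.

In a bad $k$-block choose two bad children, then two bad children in each of them, and so on. This yields a thin set of $2^k$ bad sites, for which there are at most $b^{6\cdot2^k}$ possibilities. A $k$-block is therefore bad with probability at most $\eps_k=(Cb^6\eps')^{2^k}$. As $L^3\eps_{k_0}\to0$, the set $\Omega_*$ is a carpet with high probability, and (b) follows.

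It remains to bound its size. Let $f_k$ be the fraction of bad $k$-blocks. For fixed $j$ and $k$, the thin sets of $j$ such blocks in different $k_0$-blocks have a thin union when $L$ is large. Hence $\EE f_k^j\le\eps_k^j+o(1)$ for every $j$, and $f_k\le2\eps_k$ with high probability. Also $\EE\sum_{k>k'}f_k\le\sum_{k>k'}\eps_k$, which tends to zero as $k'\to\infty$. So $\sum_kf_k\le1/2$ with high probability, which completes the proof of (a).
\end{proof}

\subsection{Exchanging the ends of two trails}

In this subsection the network is arbitrary, and the matching is uniform among those without dead circuits. For an unpinned edge $e$, let $\Gamma_e$ be the part of its circuit from $e$ up to and including the first pinned edge. We say that $\Gamma_e$ visits the heads of its unpinned edges.

\begin{lemma}\label{lem:swap}
Let $e\ne e'$ be unpinned, and let $\mathcal A$ be the event that $\Gamma_e$ and $\Gamma_{e'}$ have no common edge. There are an event $\mathcal N\subset\mathcal A$ and an involution of $\mathcal A\setminus\mathcal N$ that exchanges the successors of one unpinned edge of $\Gamma_e$ and one of $\Gamma_{e'}$, and changes nothing else. The probability of $\mathcal N$ is at most the probability that $e^+\not\sim e'^+$ in a uniformly random forest.
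\end{lemma}

\begin{proof}
Let $x_0=e^+$, and let $x_{j+1}$ be the head of the edge by which $\Gamma_e$ leaves $x_j$ for the last time. Stop when this edge is pinned. Let $\mathcal N$ be the part of $\mathcal A$ on which $\Gamma_{e'}$ visits none of the $x_j$.

On $\mathcal A\setminus\mathcal N$ let $j$ be minimal such that $\Gamma_{e'}$ visits $x_j$. Cut $\Gamma_e$ where it enters $x_j$ after its last exit from $x_{j-1}$, or just after $e$ if $j=0$. Cut $\Gamma_{e'}$ at its first arrival in $x_j$. Exchange the continuations. Both new trails end in pinned edges, so no dead circuit appears. Neither continuation visits $x_0,\dots,x_{j-1}$. Hence the new matching has the same $x_0,\dots,x_j$, the same minimal index and the same cuts, and the map is an involution.

To count $\mathcal N$, traverse the trails that begin just after an edge of $\cP\cup\{e,e'\}$ and end with the next such edge. Do this in a fixed order of the starting points, ending with $e$ and then $e'$. Every edge is traversed once, and the order of the exits from each vertex determines the matching. Following last exits from any vertex, one moves forward in time until one reaches $\cP\cup\{e,e'\}$. From $e'^+$ one reaches the pinned edge of $\Gamma_{e'}$. On $\mathcal N$, from $e^+$ one passes through the $x_j$ and reaches the pinned edge of $\Gamma_e$, which is a different one. The last exits thus form a forest with $e^+\not\sim e'^+$. Each forest is compatible with at most $\prod_x(d_x-1)!$ exit orders. Division by \eqref{eq:best} proves the claim.
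\end{proof}

\section{Proof of the main theorem}\label{sec:final}

Fix $K$, $m$ and $\eps$ as required in Propositions~\ref{prop:rare} and~\ref{prop:live}, and then a small $a$. In Sections~\ref{sec:visit} and~\ref{sec:PD} constants may depend on all of these. Let $\alpha=\gamma/100$.

Color each particle \emph{green}, independently of everything else, with probability $L^{-3+\alpha}$. We pin the green particles and the particle at time $2n$ of each link on a bond inside $Q_*$. An edge is pinned if it contains a pinned particle. By Lemma~\ref{lem:uniform}, the matching is still uniform given $\mathcal F$ and the pinned edges. By a \emph{stretch} we mean a sequence of distinct consecutive particles of a cycle, with their unit paths. First moment bounds and \eqref{eq:degree} show that with high probability
\begin{equation}\label{eq:pins}
\begin{gathered}
\text{there are at most $L^{2\alpha}$ pins, at most $L^{\alpha/4}$ of them are not green,}\\
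\text{and every stretch of $L^{3-\alpha/2}$ particles contains a green one.}
\end{gathered}
\end{equation}
By Proposition~\ref{prop:live} a good carpet exists with high probability. Let $\Omega$ be the first one in a fixed enumeration of all carpets. Windows at sites of $\Omega$ are called \emph{core windows}.

\subsection{All long stretches visit the carpet}\label{sec:visit}

Let $s=1/\lceil\ln^2L\rceil$ and divide $[0,1]$ into \emph{grid intervals} of length $s$. Let $\mathcal G$ be the event that $\Omega$ exists and that the following holds:
\begin{itemize}
\item $O_x\le(\ln L)^{2/5}$ at every open site;
\item every cell contains at most $\ln^2L$ particles;
\item on each grid interval, every unit path has diameter at most one.
\end{itemize}
These statements hold with high probability. The first follows from \eqref{eq:open} and the second from \eqref{eq:exp}. For the third, \eqref{eq:mecke} and Lemma~\ref{lem:dom} with $j=1$ bound the expected number of violations by $CL^3s^{-1}e^{-c/s}$.

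\begin{lemma}\label{lem:visit}
With high probability, every stretch of $L^\alpha$ particles meets a core window.
\end{lemma}

\begin{proof}
Suppose that $\mathcal G$ holds and that such a stretch, starting at particle $i$, meets no core window. It visits at least $L^\alpha/\ln^2L$ cells, so its diameter is at least $L^{\alpha/4}$. By Lemma~\ref{lem:carpet}(c) there are $j=\lfloor L^{\alpha/5}\rfloor$ grid intervals along the stretch during which it meets the cell of a deep site. We can choose these cells at distance at least $\ln^3L$ from each other, from $Q_*$ and from the two ends of the stretch. None of these intervals lies in a link. Such a link would have both windows in $\Omega$ and would be contained in the stretch.

\emph{The insertion.} Take one of these intervals, with deep site $x$ and endpoints $u,w$. Replace the path on it by a path from $u$ to $w$ in $Q_x(4)$ of duration $s+7n$. This creates $7n$ particles. We mark the first and the $n$-th of them and no others, and none is green. The $n$-th then starts a piece, which we require to be a link on a fixed bond at $x$. We keep the set of open sites.

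The first new particle does not start a piece. An old mark whose next $5n$ unit paths include the changed one did not start a link before. It does not start a piece now, because the first new particle is marked. So the links are the old ones and the new one. The pins and the live cycles are unchanged, and the new link lies on a bond that already had a live link. Hence the family of good carpets, and with it $\Omega$, is unchanged.

\emph{Its weight.} Fix everything outside the interval. The old paths have total weight at most $p_s(u-w)\le Cs^{-3/2}$. The allowed new paths have Wiener measure at least $c$, and the marks and colors cost a constant factor. As $v$ is bounded, the new interaction is at most $C(1+O_x)$.

The probabilities \eqref{eq:open} change only at sites $y$ within distance $10$ of $x$, and these are open. For them $O_y$ changes by at most $C$, so the exponential in \eqref{eq:open} changes by a factor of at least $e^{-C(1+O_y)^2}$. The old ratio $\min Z_y/Z_y(\mathrm{id})$ is at most one. The new one is at least $e^{-C(1+O_y)^2}$, since there are at most $O_y+C$ windows at $y$ and $U_y\le C(1+O_y)^2$. On $\mathcal G$ we have $O_y^2=o(\ln L)$. The new configurations therefore have at least $L^{-o(1)}$ times the weight of the old ones.

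\emph{The count.} Let $k=\lceil20/\alpha\rceil$ and make the insertion in any $k$ of the $j$ intervals. Given the new configuration and $i$, the inserted windows are the first $2k$ core windows after $i$. This determines the inserted particles, and it determines the grid intervals up to $s^{-k}$ choices. Summing over $i$ and the choices of intervals gives
\[
\binom jk L^{-o(1)}\ \EE\big[\one_{\mathcal G}\,\#\{i\text{ starting a stretch as above}\}\big]\le s^{-k}\,\EE N .
\]
The expectation on the left is thus at most $L^{-1+o(1)}$.
\end{proof}

\subsection{The Poisson--Dirichlet law}\label{sec:PD}

Let $\mathcal F'$ be generated by $\mathcal F$, the pinned edges, the dead circuits, and the matchings at the open sites outside $\Omega$. The first three of these determine $\Omega$. Delete the dead circuits, concatenate edges at the sites outside $\Omega$, and discard the circuits that never reach $\Omega$. We obtain a network $\mathcal D$ with vertex set $\Omega$ and at least one edge on each bond. Given $\mathcal F'$, its matching is uniform among those without dead circuits.

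Let $\Sigma$ be the number of particles on $\mathcal D$, with $\Sigma=0$ if there is no good carpet. By \eqref{eq:pins} and Section~\ref{sec:visit}, the following $\mathcal F'$-measurable properties hold with high probability:
\begin{itemize}
\item $\Sigma\ge cL^3$, all degrees are at most $\ln L$, and at most $L^{2\alpha}$ edges are pinned;
\item each edge carries at most $2L^\alpha$ particles, and its ends are at distance at most $L^{2\alpha}$.
\end{itemize}
We assume them from now on. By the same results, with high probability all cycles outside $\mathcal D$ have length $o(L^3)$.

Fix $k$ and choose edges $e_1,\dots,e_k$ of $\mathcal D$ independently, with probabilities proportional to their particle numbers. Each $e_i^+$ equals a given site with probability at most $L^{-3+2\alpha}$. By \eqref{eq:pins}, with high probability every trail $\Gamma_e$ carries $o(L^3)$ particles. Two such trails share an edge only if one contains the other. So with high probability the $e_i$ are unpinned and the $\Gamma_{e_i}$ are pairwise edge-disjoint.

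We claim that $e_1^+\sim e_2^+$ with high probability in a uniform forest of $\mathcal D$. Let $S$ be the set of vertices on the forest path from $e_1^+$. With high probability $e_1^+$ is at distance at least $L^{1/2}$ from all pinned edges, and then $|S|\ge L^{1/3}$. Let $h(y)$ be the probability that the simple random walk on $\mathcal D$ started at $y$ uses a pinned edge before it reaches $S$. By Wilson's algorithm for directed graphs \cite{Wilson}, the forest path from $y$, given the one from $e_1^+$, is the loop erasure of this walk. Hence $y\not\sim e_1^+$ has conditional probability at most $h(y)$.

The function $h$ vanishes on $S$. Off $S$, $\cL h(y)$ is the number of pinned edges leaving $y$. Thus \eqref{eq:form} gives $\cE(h)\le4\langle h,\cL h\rangle\le4L^{2\alpha}$. By Lemma~\ref{lem:carpet}(b), the mean of $h(e_2^+)$ is at most
\[
L^{-3+2\alpha}\sum_{y\in\Omega}h(y)\le CL^{2\alpha}\big(L^{2\alpha-\gamma/3}\big)^{1/2}\longrightarrow0 .
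\]
This proves the claim.

Define $\varsigma\in S_k$ by letting $e_{\varsigma(i)}$ be the next chosen edge after $e_i$ on its circuit. Apply Lemma~\ref{lem:swap} to $e_i$ and $e_j$. The involution preserves the union of $\Gamma_{e_i}$ and $\Gamma_{e_j}$, and hence the event that all $k$ trails are disjoint. On this event it exchanges the ends of the two trails, and so it maps $\varsigma$ to $\varsigma\circ(i\,j)$. The exceptional event has probability $o(1)$ by the claim. Transpositions generate $S_k$, and therefore
\begin{equation}\label{eq:uniformperm}
\EE\sum_{\varsigma_0\in S_k}\Big|\PP(\varsigma=\varsigma_0\,|\,\mathcal F')-\frac1{k!}\Big|\longrightarrow0 .
\end{equation}

The cycles of $\varsigma$ form the partition obtained by sampling $k$ independent particles of $\mathcal D$ and grouping them by their cycles under $\sigma$. The cycles of a uniform permutation form the partition obtained by sampling from $\mathrm{PD}(1)$ \cite[Ch.~3]{Pitman}. By Kingman's continuity theorem \cite[Thm.~2.3]{Pitman}, convergence of the sampled partitions for every $k$ is equivalent to convergence in distribution of the ranked masses. Because \eqref{eq:uniformperm} is conditional on $\mathcal F'$, the cycle lengths on $\mathcal D$, divided by $\Sigma$, converge to $\mathrm{PD}(1)$ and are asymptotically independent of $\Sigma$.

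Finally, $\Sigma/(\bar\rho L^3)$ has mean at most one and is bounded below with high probability. Along a subsequence it converges in distribution to some $\nu\ge c$. This proves Theorem~\ref{thm:main}(a).

\subsection{The number of particles in macroscopic cycles}

The law of $\nu$ is determined by \eqref{eq:main}, so we may choose the auxiliary parameters anew. In this subsection constants are again independent of $a$, and $o(1)$ refers to $L\to\infty$ followed by $a\to0$. By \eqref{eq:exp}, $N/L^3$ is uniformly integrable. Events that fail with vanishing probability can thus be ignored in expected densities.

Let $N^{\mathrm{short}}$ be the number of particles in short cycles. For a free loop of length $j$ the mean of $U(\omega)+U(\omega|\eta)$ is at most $Caj$, by Lemma~\ref{lem:bridge} and translation invariance. Jensen's inequality in \eqref{eq:mecke} gives $\EE N^{\mathrm{short}}\ge(\rc-o(1))L^3$. The bound on factorial moments gives $\EE(N^{\mathrm{short}})^2\le(\rc+o(1))^2L^6$. Hence
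\begin{equation}\label{eq:short}
\EE\,|N^{\mathrm{short}}/L^3-\rc|=o(1).
\end{equation}

Call a cycle \emph{pale} if it is long and has no green particle, and let $N^{\mathrm{pale}}$ count the particles in such cycles. The short cycles with a pin, and the cycles with a pin outside $\mathcal D$, contain at most $L^{4\alpha}$ particles with high probability. So $|N-N^{\mathrm{short}}-\Sigma|\le N^{\mathrm{pale}}+L^{4\alpha}$. In view of \eqref{eq:mu} and \eqref{eq:short}, it remains to show that $\EE N^{\mathrm{pale}}/L^3$ is small.

A particle in a pale cycle starts a piece with probability $q(1-q)^{5n}$. Resampling the path of a piece does not affect whether its cycle is pale. Let $e$ be a bond at $x$. We use \eqref{eq:wide}, \eqref{eq:trapped} and \eqref{eq:resample}, which hold for any threshold $\delta$, and obtain
\[
q(1-q)^{5n}\,\EE\sum_{i\text{ pale}}\varphi_x(i)\le C\bar qK^3e^{-cK^2}+C_K\delta\bar q+o(1)+\frac{\EE\,\#\{\text{pale links on }e\}}{c_{K,\delta}\,\vartheta}.
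\]
The term $o(1)$ accounts for the event that $e$ is irregular, by Cauchy--Schwarz.

We average over $x$ and $e$. By \eqref{eq:pins}, the pale cycles that contain a pin have at most $L^{3-\alpha/4}$ particles in total, so they do not contribute. By Proposition~\ref{prop:live}(b),(c) and \eqref{eq:degree}, the expected number of the other pale links on $e$ is at most $C_K\bar m\sqrt{\eps'}+o(1)$. Since $\bar m=\bar q\vartheta$, $q=\bar q/\xi^3$ and $\ell\ge\xi$, we arrive at
\[
L^{-3}\,\EE N^{\mathrm{pale}}\le CK^3e^{-cK^2}+C_K\delta+C_{K,\delta}\sqrt{\eps'}+o(1).
\]
Choose $K$ large, then $\delta$ small, then $\eps'$ small. This $\delta$ need not be the one used to prove Proposition~\ref{prop:rare}, as neither enters the construction of the network. The right side becomes arbitrarily small. Thus $\nu$ is arbitrarily close in mean to $1-\rc/\bar\rho=1-\theta^{3/2}$ for small $a$. This proves Theorem~\ref{thm:main}(b). \qed

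\appendix
\section{Some properties of Brownian bridges}

\begin{lemma}\label{lem:bridge}
Consider independent Brownian bridges with arbitrary endpoints and integer durations at most $5n$.
\begin{enumerate}
\item[(a)] A bridge of duration $j$ satisfies $E\,U(\omega)\le Caj$.
\item[(b)] Two bridges satisfy $E\,U(\omega|\omega')\le C$.
\item[(c)] Suppose that both have duration $\tau$ and endpoints in $B_x$, that their starting points are at least $\sqrt a$ apart, and that the same holds for their final points. Then $E\,U(\omega|\omega')\le C\sqrt a$.
\end{enumerate}
\end{lemma}

\begin{proof}
An isotropic Gaussian vector $G$ of variance $t$, with any mean, satisfies $E\,v(G)\le C\min(a^{-2},at^{-3/2})$. Two positions of one bridge at lag $l$ differ by such a vector with variance at least $\min(l,j-l)$. Summing over $1\le l<j$ and integrating over time proves (a).

For two bridges we integrate over pairs of times that are congruent modulo one. If $d$ and $d'$ are their distances from the nearest ends of the two time intervals, the difference of the positions has variance at least $d+d'$. The pairs with $d+d'\ge a$ contribute at most $Ca(\sqrt n+a^{-1/2})\le C\sqrt a$. If $d+d'<a$, both times are near the start or both are near the end. These pairs contribute at most $C\int_0^a\min(a^{-2},at^{-3/2})\dd t\le C$, which proves (b).

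Under the assumptions of (c), the mean of the difference has length at least $\sqrt a/2$ at these times. Its density on the support of $v$ is then at most $Ca^{-3/2}$, and the contribution is at most $Ca\cdot a\cdot a^{-3/2}=C\sqrt a$.
\end{proof}

\end{document}
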